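# Groups with ET0L word problem are virtually free, and the word problem of ℤ² is not indexed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Ciobanu, Elder and Ferov: a finitely generated group has ET0L word problem if and only if it is virtually free, and EDT0L word problem if and only if it is finite. For the larger class of indexed languages, we prove that the word problem of ℤ² is not indexed, which is Marsh's 1985 conjecture on the language MIX. We also prove that amenable groups with indexed word problem are virtually cyclic.

## 1. Introduction

All groups are finitely generated. The *word problem* of a group is the set of words in its generators that represent 1. By Muller–Schupp [MS] and Dunwoody [D], it is context-free exactly when the group is virtually free. There are strict inclusions

$$\text{context-free}\subset\text{ET0L}\subset\text{indexed},$$

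and it has long been asked whether the larger classes contain the word problem of any other group. Ciobanu, Elder and Ferov [CEF, Conjecture 8.2] conjectured the following answer for ET0L and its deterministic subclass EDT0L.

**Theorem A.** *A group has ET0L word problem if and only if it is virtually free. It has EDT0L word problem if and only if it is finite.*

For indexed languages we prove two results.

**Theorem B.** *The word problem of $\mathbb Z^2$ is not indexed. Equivalently, the language* MIX *of words over $\{a,b,c\}$ with equally many occurrences of each letter is not indexed.*

**Theorem C.** *An amenable group has indexed word problem if and only if it is virtually cyclic.*

**Previous results.** Gilman and Shapiro [GS] proved virtual freeness for accessible groups whose word problem is accepted by a deterministic nested stack automaton with limited erasing. Bishop, Elder, Evetts, Gallot and Levine [BEEGL] proved that a group with EDT0L word problem is torsion.

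Kanazawa and Salvati [KS] proved that MIX is not a tree-adjoining language. Yuyama [Y] recently proved that the word problem of $\mathbb Z^3$ is not a well-nested multiple context-free language. Both classes are properly contained in the indexed languages. Theorem B was conjectured by Marsh in 1985 and, for groups, by Elder in 2007. It implies the Kanazawa–Salvati conjecture that MIX is not well-nested multiple context-free. These conjectures are surveyed, and listed as open, in [Y].

Bounded automata groups have ET0L co-word problem [BE], and ET0L membership problem for stabilisers of eventually periodic rays [BDMNPR]. They are amenable [BKN], so by Theorem C their word problem is not even indexed unless they are virtually cyclic.

We do not classify all groups with indexed word problem. For example, we leave that question open for hyperbolic surface groups.

We prove B, then C, then A; each uses the previous one. Apart from that of Section 2, notation is local to Section 3, to Section 4, and to Sections 5–6.

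## 2. Indexed grammars

ET0L and indexed languages are closed under inverse homomorphisms [RS, A]. So having a word problem in either class is independent of the generators and passes to finitely generated subgroups. This gives the equivalence in Theorem B, since MIX is the word problem of $\mathbb Z^2$ for the monoid generators $(1,0),(0,1),(-1,-1)$. The *value* of a word is the element it represents.

By [A], the nonempty words of an indexed language are generated by rules

$$A\to BC,\qquad A\to Bf\ \text{(push)},\qquad Af\to B\ \text{(pop)},\qquad A\to a.$$

An internal node of a derivation tree is labelled by a nonterminal and a stack. A binary rule copies the stack to both children, and a terminal rule discards it. The leaves are the letters of the word. The *yield* $[\nu]$ of a node $\nu$ is the interval of positions below it. Two yields are nested or disjoint. For a set $N$ of nodes, $[N]$ is the union of their yields.

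Fix such a grammar for a word problem, with $k$ nonterminals. A label $(A,\sigma)$ is *useful* if it occurs in a derivation tree. Words derived from a useful label can be substituted for one another. By cancellation they all have the same value, which we call $g(A,\sigma)$.

The *frontier* $\operatorname{Fr}(\nu)$ of an internal node consists of the first nodes below $\nu$ that are letters or have a shorter stack than $\nu$. The frontier of a letter is itself. The yields of $\operatorname{Fr}(\nu)$ partition $[\nu]$, and its internal members all have the same stack. The derivation between $\nu$ and $\operatorname{Fr}(\nu)$ never inspects the stack below the top symbol of $\nu$. We have the following recursion.

- At a pop or terminal rule, $\operatorname{Fr}(\nu)$ is the child of $\nu$.
- At a binary rule with children $\nu_0,\nu_1$, it is $\operatorname{Fr}(\nu_0)\cup\operatorname{Fr}(\nu_1)$.
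- At a push with child $\nu'$, it is $\bigcup_{\mu\in\operatorname{Fr}(\nu')}\operatorname{Fr}(\mu)$.

## 3. Proof of Theorem B

Suppose the grammar generates the word problem of $\mathbb Z^2$ over the four unit vectors. We construct a closed polygon whose fine structure forces its derivation tree to branch deeply, and whose coarse structure forbids this.

### 3.1. Cells

The *type* of a stack $\sigma$ is the set of $A$ for which $(A,\sigma)$ is useful. If $\sigma,\sigma'$ have the same type, then so do $f\sigma,f\sigma'$. Indeed, a node with stack $f\sigma$ lies between a push onto $\sigma$ and the frontier of the child of that push. We may replace $\sigma$ by $\sigma'$ in that part of the tree and complete the derivation.

A *row* is a set of nodes with disjoint yields whose internal members have a common stack $\sigma$. Its *profile* sends each stack $\sigma'$ of the same type to the sum of the values of the members after $\sigma$ is replaced by $\sigma'$. A row is *null* if its profile is zero.

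If $\nu$ has label $(A,f\sigma)$, the profile of $\operatorname{Fr}(\nu)$ is $\sigma'\mapsto g(A,f\sigma')$. If $\nu$ has empty stack, its frontier consists of letters. In both cases, the frontiers of the members of a null row together form a null row.

A profile depends only on the type and on the number of members carrying each nonterminal or letter. There are finitely many types and finitely many profiles of frontiers. By Dickson's lemma there is therefore $K_0\ge2$ such that:

- every null row is a disjoint union of null rows with at most $K_0$ members;
- every row with the profile of a frontier has a subrow with the same profile and at most $K_0$ members.

In a given derivation tree, choose $E(\nu)\subseteq\operatorname{Fr}(\nu)$ from the leaves upwards, with the same profile as $\operatorname{Fr}(\nu)$ and at most $K_0$ members. At letters, pops and terminal rules put $E(\nu)=\operatorname{Fr}(\nu)$. At a binary rule or a push, choose $E(\nu)$ inside

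$$F=E(\nu_0)\cup E(\nu_1)\qquad\text{or}\qquad F=\bigcup_{\mu\in E(\nu')}E(\mu)$$

respectively. By the preceding remarks, $F$ has the required profile.

Call $Z(\nu)=[\nu]\setminus[E(\nu)]$ a *context*. Call the yield of a null row with at most $K_0$ members a *bundle*. Put $K=K_0^2+K_0+1$. Each context or bundle has value zero and is a union of at most $K$ intervals.

**Lemma 3.1.**

1. *There is a finite rooted tree of sets of positions, called cells. The root is the whole word, and every other cell is a context or a bundle. Each leaf has at most $K$ positions. Every other cell is the disjoint union of at most $K$ children.*
2. *If $\mu$ is below $\nu$ and $Z(\mu)\not\subseteq Z(\nu)$, then $[\mu]\cap Z(\nu)=\emptyset$.*

*Proof.* The whole word is the context of the root together with a bundle of letters. At a binary rule, $Z(\nu)$ is the disjoint union of $Z(\nu_0)$, $Z(\nu_1)$ and $[F\setminus E(\nu)]$. At a push, it is the disjoint union of $Z(\nu')$, the $Z(\mu)$ for $\mu\in E(\nu')$, and $[F\setminus E(\nu)]$. The null row $F\setminus E(\nu)$ splits into bundles. All other contexts are empty.

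A bundle $[N]$ is a leaf if $N$ consists of letters. Otherwise it splits into the $Z(\nu)$ for $\nu\in N$ and the bundles of the null row $\bigcup_{\nu\in N}E(\nu)$. This proves (1).

These decompositions show, by induction on $\nu$, that either $Z(\mu)\subseteq Z(\nu)$ or $\mu$ is at or below a member of $E(\nu)$. This proves (2). ∎

### 3.2. A word that cannot be swept

A set of positions in a word over $\{+1,-1\}$ is *$M$-sweepable* if it can be listed so that every initial segment of the list is a union of at most $M$ intervals and has sum in $[-M,M]$. The next lemma is a version of lower bounds in [R, CV, BEEGL].

**Lemma 3.2.** *For every $M$ there is a nonempty word $T$ of sum zero such that, for all $n$, no $M$-sweepable set in $T^n$ contains a whole copy of $T$.*

*Proof.* A *window* is a consecutive part of the list. With $D=2M$, it is a union of at most $D$ intervals and has sum in $[-D,D]$. Put $T_0={+}{-}$ and

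$$T_j=\bigl({+}\,T_{j-1}^{12D}\bigr)^N\,{-}^N,\qquad a=|T_{j-1}|,\quad N=4D(a+1).$$

The displayed signs have *level* $j$, and the final ${-}^N$ is the *descent*. Take $T=T_{2M+1}$.

Suppose a window contains a copy of $T_j$ and no letter of higher level. Let $W$ be the smallest subwindow containing the descent of this copy. Let $u$ and $v\ge N$ count its plus and minus signs of level $j$.

In each interval of $W$, the letters of lower level have sum in $[-a,a]$. So $|u-v|\le D(a+1)=N/4$, which gives $u\ge2D$ and $u+v\le3u$. All but $D$ of the $u$ plus signs are followed in $W$ by $12D$ copies of $T_{j-1}$. Thus $W$ has at least $6Dua$ letters of lower level.

The letters of level $j$ cut $W$ into fewer than $3u$ windows. One of these has at least $2Da$ letters, so it contains an interval of length $2a$, and hence a copy of $T_{j-1}$. It has no letter of level $j$ or higher. The descent has letters listed both before and after it.

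If the whole set contained a copy of $T$, we could repeat this step $2M+1$ times. The initial segment ending with the last window would contain some but not all of each of $2M+1$ disjoint descents. A union of $M$ intervals cannot do so. ∎

Fix $T$ for the constant $M=M(k,K)$ found in Step 3 below, and put $p=|T|$.

### 3.3. The polygon

We use rational lengths and scale by a common denominator at the end.

A *zigzag* with parameters $n,a,b$ consists of $n$ equal *periods*. A period consists, for $i=1,\dots,p$, of a leftward *tread* of length $2^ib$ followed by a vertical *step* of displacement $aT(i)$.

A *block of rank 0* is a rightward segment of length 1 followed by an upward segment, its *marker*. Put

$$\rho_0=1,\qquad \ell_j=360K^22^p\rho_{j-1},\qquad \rho_j=(\ell_j+1)\rho_{j-1}.$$

A *block of rank $j$* consists of $\ell_j+1$ blocks of rank $j-1$ followed by a zigzag of horizontal length $\ell_j$. We say this zigzag has rank $j$. The block has total rightward length $\rho_j$ and horizontal displacement at least 1.

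The polygon consists of a block $U$ of rank $J=2kK+2$, closed up by a leftward and a downward segment. Its $i$-th marker has length $2^ih$, where $h=K+2$.

Number all the zigzags $\lambda_1,\lambda_2,\dots$ and give $\lambda_s$ the step length $a_s=p^{-s}$. Every factor of $\lambda_s$ then has vertical displacement at most $p^{1-s}\le1$ in absolute value.

We choose the numbers of periods $n_s$ in order. To choose $n_s$, mark some positions as *pins*. Pin the first and last letter of every zigzag. Cut all vertical segments outside $\lambda_s,\lambda_{s+1},\dots$ into parts of length at most $a_s$, and pin the first letter of each part. A pin-free interval outside $\lambda_s$ now has vertical displacement at most $a_s$ in absolute value.

The number of pins has a bound $\pi_s$ independent of $n_s,n_{s+1},\dots$ and of the scaling. Put $n_s=120K^2\pi_s$. The horizontal length of $\lambda_s$ then determines $b_s$.

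Fix a derivation tree of the polygon.

### 3.4. Ladders

A *ladder* for a zigzag $\lambda$ is a chain of four nodes whose yields meet $\lambda$, do not contain it, and extend beyond the same end of it. Its three *gaps* are the parts outside $\lambda$ of the differences between consecutive yields.

**Lemma 3.3.** *Every zigzag of rank $j$ has a ladder in which each gap contains a whole block of rank $j-1$.*

*Proof.* Fix $\lambda=\lambda_s$ and its pins, and drop the index $s$. Call the first letter of each step of $\lambda$ a *token*. With their signs, the tokens spell $T^n$. Write $\Sigma(Q)$ for the sum of the tokens in $Q$. The vertical displacement of a pin-free interval differs from $a\Sigma$ by at most $2a$. Hence

$$|\Sigma(Q)|\le2m\quad\text{if $Q$ is a pin-free union of $m$ intervals of total value zero.}\tag{1}$$

An interval containing no whole tread of $\lambda$ has at most one token.

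Call a cell *good* if it is a context containing a whole tread of $\lambda$. The inclusion-minimal good cells are pairwise disjoint. Let $\gamma$ be their number, and put one more pin in each. A pin-free context in the cell tree now has at most $K$ tokens.

*Step 1. The tokens of a pin-free cell with at most $2K^2p$ tokens are $M_1$-sweepable, where $M_1=M_1(k,K)$.*

This is clear for contexts, so consider a bundle $[N_0]$. Each member of $N_0$ lies inside $\lambda$ or is disjoint from it. Together they meet at most $q=2K^2+2K$ periods. Form the null rows $N_{i+1}=\bigcup_{\nu\in N_i}E(\nu)$. Call a member *long* if its yield contains a whole tread of $\lambda$.

Suppose a long member lies in one period and its last whole tread has index $t$. Its horizontal length is then in $[2^tb,2^{t+2}b)$. So each period contains at most two disjoint long members of a given value. At most $q$ members cross from one period to another. The internal members of a row take at most $k$ values, so $N_i$ has at most $3qk$ long members.

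Let $Q_i$ be the set of tokens in these long members. The sets $Q_i$ decrease to $\emptyset$, and each is a union of at most $3qk$ intervals of tokens.

If $\nu$ is long, then $Z(\nu)\subseteq\lambda$ has value zero and no rightward letter. So it contains no tread and at most $K$ tokens. Each member of $E(\nu)$ that is not long has at most one token. Therefore $|Q_i\setminus Q_{i+1}|\le6qkK$. Likewise, at most $K$ tokens of the bundle lie outside $Q_0$.

Split $N_i$ into null rows of size at most $K$ and keep those containing a long member. The result is a null row of size at most $3qkK$. Applying (1) and discarding the members that are not long gives $|\Sigma(Q_i)|\le9qkK$. Listing the tokens from the smallest $Q_i$ outwards proves Step 1.

*Step 2. Every pin-free cell has at most $2Kp$ tokens.*

A lowest counterexample has at most $2K^2p$ tokens, so Step 1 applies to it. One of its intervals has more than $2p$ tokens and so contains a copy of $T$. This contradicts Lemma 3.2, since $M\ge M_1$.

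*Step 3. Let $C_0\supseteq\dots\supseteq C_m$ be cells such that $C_{i+1}$ is the only child of $C_i$ containing a pin. Then $C_0\setminus C_m$ has at most $4Kp$ tokens.*

Sweep the pin-free children of $C_0$, then those of $C_1$, and so on. An initial segment consists of the tokens of $C_0\setminus C_i$, those of at most $K$ whole cells, and part of one sweep. By (1), this is an $M$-sweep for $M=M_1+6K^2$. Since $C_0\setminus C_m$ is a union of at most $2K$ intervals, Lemma 3.2 gives the bound.

*Step 4. Construction of the ladder.*

The cells containing pins form a tree with at most $\pi+\gamma$ leaves. It splits into at most $2(\pi+\gamma)$ paths as in Step 3. For one of these paths, any given token lies in $C_0\setminus C_m$, in a pin-free child of $C_m$, or in a leaf $C_m$. Hence

$$np\le2(\pi+\gamma)(4Kp+2K^2p)\le12K^2p(\pi+\gamma),$$

and so $\gamma\ge9\pi$.

Each minimal good cell $Z(\nu)$ has value zero and contains a tread. So it has rightward length at least $2b>\ell_j/(n2^p)$. In particular, $[\nu]$ extends beyond $\lambda$.

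By Lemma 3.1(2), at most one of these yields contains $\lambda$. At least $4\pi$ of the others extend beyond the same end, so they form a chain $[\nu_1]\supseteq[\nu_2]\supseteq\cdots$. Again by Lemma 3.1(2), $Z(\nu_i)$ misses $[\nu_{i+1}]$.

The ladder $\nu_1,\nu_{\pi+1},\nu_{2\pi+1},\nu_{3\pi+1}$ therefore has rightward length at least $\pi\ell_j/(n2^p)=3\rho_{j-1}$ in each gap. Such a gap contains a whole block of rank $j-1$. ∎

### 3.5. The contradiction

Call a node *heavy* if its yield contains a whole marker. The *Strahler number* $s(\nu)$ of a heavy node is the largest number obtained from two rules. First, $s(\nu)\ge1$. Second, $s(\nu)\ge j+1$ if $\nu$ has two heavy descendants with disjoint yields and $s\ge j$.

**Lower bound.** We use the ladders of Lemma 3.3. We claim that a gap containing a block of rank $j\ge1$ contains the yield of a node with $s\ge j$.

Let the gap lie between $[\nu]\supset[\nu']$ in the ladder of $\lambda$. Let $\lambda'$ be the zigzag ending the block, with ladder $[\mu_1]\supset\dots\supset[\mu_4]$. Each $[\mu_i]$ meets $\lambda'\subseteq[\nu]$ without containing it, so $[\mu_i]\subseteq[\nu]$.

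If $[\mu_2]$ left the gap, it would contain $[\nu']$. The far ends of $\mu_1$ and $\mu_2$ would then both lie in $\lambda$, and the gap between them would contain no block. So $[\mu_2]$ lies in the given gap. It contains two disjoint gaps, each containing a block of rank $j-1$. The claim follows by induction.

Applying the claim to the zigzag of rank $J$ gives a node $\nu$ with $[\nu]\subseteq U$ and $s(\nu)\ge J-1>2kK$.

**Upper bound.** In an interval of $U$, the zigzags contribute at least $-2$ to the vertical displacement. Markers are longer than $2K$, so no context inside $U$ contains a whole marker.

Put $N_0=\{\nu\}$ and $N_{i+1}=\bigcup_{\eta\in N_i}E(\eta)$. An interval of $U$ whose last whole marker is the $t$-th has vertical displacement in $[2^th-2,\,2^{t+2}h-2)$. So each $N_i$ has at most $2k$ heavy members.

The *stage* of a heavy node $\mu$ at or below $\nu$ is the largest $i$ for which $\mu$ is at or below some $\eta\in N_i$. Since $[\mu]\not\subseteq Z(\eta)$, the node $\mu$ is an ancestor of a member of $E(\eta)$. Thus at most $2kK$ heavy nodes of one stage can have disjoint yields.

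On the other hand, a node with $s\ge j$ has in its subtree $j$ heavy nodes of one stage with disjoint yields. To see this, note that along a path the stage increases by at most one at each step, and only at pops. For $j>1$, take a binary node in the subtree whose two children have $s\ge j-1$. By induction they give families at stages $i_1\le i_2$. The path from the second child to its family contains a heavy node of stage $i_1$. Add this node to the first family.

Hence $s(\nu)\le2kK$, a contradiction. This proves Theorem B. ∎

## 4. Proof of Theorem C

Virtually cyclic groups have context-free word problem. Conversely, let $G$ be amenable with indexed word problem. A virtually nilpotent group that is not virtually cyclic contains $\mathbb Z^2$. By Theorem B it therefore suffices to prove that $G$ is virtually nilpotent. Suppose it is not.

Use a symmetric alphabet in which half the letters represent 1. Let $P$ be the Markov operator of the corresponding random walk, so $0\le P\le1$. Let $\tau$ be the trace on the group von Neumann algebra. A uniformly random word of length $n$ is trivial with probability $p_n=\tau(P^n)$.

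The function $\psi(t)=-\log\tau(P^t)$ is nonnegative, nondecreasing and concave for $t>0$. By Kesten's criterion, $\psi(n)/n\to0$. By the theorems of Gromov and Varopoulos [VSC, Chapter VI], $p_n$ decays faster than every power of $n$. So $\psi(n)/\log n\to\infty$.

The noncommutative Hölder inequality [FK] states that $|\tau(x_1\cdots x_m)|\le\prod_i\tau(|x_i|^m)^{1/m}$. It gives $\tau(c_1P\cdots c_mP)\le p_m$ for all $c_i\in G$. In other words:

(∗) If $m$ letters of a word are chosen independently and uniformly, and the others are fixed, then the word is trivial with probability at most $p_m$.

Fix integers $4k<q<n$ and consider a derivation of a trivial word of length $n$. Call a node *small* if its yield is shorter than $n/q$, and *big* otherwise. For a set $S$ of nodes, let $R(S)$ be the union of the yields of the small members of their frontiers.

*There is a set $S$ of at most $q$ nodes, with disjoint yields and a common stack, such that $n/4\le|R(S)|\le3n/4$.*

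The root has $|R|=n$. Take a lowest node $\nu$ with $|R(\nu)|>3n/4$. It is a binary node or a push. In the first case one of its children works. In the second, $R(\nu)$ is the disjoint union of $R(\nu')$ and the sets $R(\mu)$ for big $\mu\in\operatorname{Fr}(\nu')$. Each of these has size at most $3n/4$. So either $\nu'$ or a subfamily of these $\mu$ works.

For each nonterminal carried by a small member of the frontier of $S$, choose one such member and call it a *sample*. Record the top stack symbol of $S$, if any. Also record the intervals and nonterminals of $S$, of its big frontier members, and of the samples. There are at most $n^{Cq}$ possible records, where $C$ depends only on the grammar.

Fix a record, which determines $R=R(S)$, and fix the letters in the samples. Let $w,w'$ be trivial words having derivations with these data. *The word that agrees with $w'$ on $R$ and with $w$ elsewhere is trivial.*

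Indeed, in the derivation of $w$, replace the part between $S$ and its frontier by the corresponding part for $w'$. Keep the subtrees of $w$ at the big frontier nodes. At each small internal frontier node, attach a copy of the corresponding sample subtree of $w$. This is a valid derivation. Its word differs from the required word only in that some small factors of $w'$ are replaced by their samples, which have the same values.

So the words with these data lie in a product set of trivial words. One coordinate is the content of $R$ outside the samples, and the other is the content of the complement of $R$. The samples have total length at most $kn/q$. Apply (∗) to each coordinate, average over the samples, and sum over records. For some $a\in[n/4,3n/4]$ we get

$$\psi(n)\ge\psi(a-kn/q)+\psi(n-a)-Cq\log n.$$

By concavity, $\psi(a-kn/q)\ge(1-4k/q)\psi(a)$ and $\psi(a)+\psi(n-a)\ge\psi(n/4)+\tfrac34\psi(n)$. Hence

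$$\psi(n/4)\le\tfrac14\psi(n)+4k\psi(n)/q+Cq\log n.$$

For large $n$ we may take $q=\lceil(\psi(n)/\log n)^{1/2}\rceil$. This gives

$$4\psi(n/4)\le(1+\varepsilon_n)\psi(n),\qquad \varepsilon_n=O\bigl((\log n/\psi(n))^{1/2}\bigr)\to0.$$

In particular $\psi(4^j)\ge2\psi(4^{j-1})$ for large $j$, so $\sum_j\varepsilon_{4^j}<\infty$. Iterating the inequality now shows that $\psi(4^j)/4^j$ is bounded away from zero. This contradicts $\psi(n)/n\to0$. ∎

## 5. Geometry of a counterexample

In this section $G$ has indexed word problem and is not virtually free. We work in its Cayley graph for a finite symmetric generating set, with closed balls $B(x,r)$.

By local finiteness and transitivity, there is $\Delta(r)>r$ with the following property. Any two neighbours of $B(x,r)$ in the same component of its complement are joined in $B(x,\Delta(r))\setminus B(x,r)$.

### 5.1. Subgroups that small balls do not separate

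**Lemma 5.1.** *There are finitely generated non-amenable subgroups $G\ge H_1\ge H_2\ge\cdots$ and numbers $D_r$ with the following property. Any two points of a left coset of $H_r$ that lie outside $B(x,D_r)$ are in the same component of $G\setminus B(x,r)$.*

*Proof.* We use the Almost Stability Theorem [DD, III.8.5]. It says that if $H$ acts on a set with finite stabilisers, then every $H$-stable class of functions on that set, modulo changes at finitely many points, is the vertex set of an $H$-tree with finite edge stabilisers.

Put $H_0=G$, and suppose $H_{r-1}$ is not virtually free. Label each $g\in G$ by its component of $G\setminus B(1,r)$, with an extra label for the ball. The class of this function is stable under right multiplication by $H_{r-1}$.

The resulting tree has an invariant subtree with finite quotient. Its vertex groups are finitely generated, since its edge groups are finite. One of them is not virtually free, as otherwise $H_{r-1}$ would be. Call it $H_r$.

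Outside a finite set, the labelling agrees with a function that is constant on left cosets of $H_r$. This gives $D_r$. By Theorem C, $H_r$ is non-amenable. ∎

### 5.2. Independent words

Fix a finite symmetric generating set for each $H_r$.

**Lemma 5.2.** *For each $r$ one can choose infinitely many infinite words over the generators of $H_r$ so that the following holds. For every $m$ and every finite set of the chosen words, there is $s_0$ such that*

$$c_0u_1^{\pm1}c_1\cdots u_m^{\pm1}c_m\ne1$$

*whenever the $u_i$ are possibly empty factors of these words and, for some $s\ge s_0$:*

- *one factor has length $s$, and the other factors from the same word have total length at most $s/2$;*
- *all factors have length at most $ms$, and all $c_i\in B(1,s^{1/3})$.*

*Proof.* We use countably many independent random Toeplitz words. Put $q_i=2^{i^2}$ for $i\ge0$. The *order* of a position $t\ge1$ is the largest $i$ with $q_i\mid t$. Positions of order $i$ that are congruent modulo $q_i^3$ receive the same random generator. Apart from this, the generators are independent and uniform.

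Given a large $s$, choose $i$ with $q_{i-1}^3<s\le q_i^3$, and put $N=s/q_i$. Then $N\ge s^{1/2}$.

The distinguished factor contains $(1-o(1))N$ distinct random variables of order $i$. The other factors from the same word contain at most $N/2+m$ positions of that order. So at least $N/3$ variables of order $i$ occur exactly once in the product.

Describe a product by its constants, signs, source words, lengths, starting positions modulo $q_i^3$, and letters of order greater than $i$. There are $o(N)$ such letters, so there are $e^{o(N)}$ descriptions. A description specifies a word in constants and in the variables of order at most $i$.

Condition on all these variables except those occurring exactly once. The probability that the word is trivial is then a matrix coefficient of a product of unitaries and at least $N/3$ Markov operators. By Kesten's criterion these operators have norm at most some $\rho<1$.

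So a violation for a given $s$ has probability at most $e^{o(N)}\rho^{N/3}$. This is summable in $s$. Apply the Borel–Cantelli lemma to each of the countably many choices of $m$ and finite set. ∎

Fix such words. We draw them as paths in $G$ by spelling each generator with a fixed word.

### 5.3. Doubling a path

We use the two-path coarse Menger theorem of [AHJKW], obtained independently with another constant in [GP]:

> Between two vertex sets of a finite graph, either there are two paths at distance at least $\delta$, or some ball of radius $129\delta$ meets every path.

We need a version that confines the paths to a bounded neighbourhood of a given set while measuring their distance in $G$.

**Lemma 5.3.** *For every integer $K\ge1$ there is $R=R(K)>K$ with the following property. Let $A_1,A_2,B_1,B_2$ be finite connected sets, called terminals, pairwise more than $R$ apart. Call a path from $A_1\cup A_2$ to $B_1\cup B_2$ a link. Let $Y$ be a finite set with at most $200\rho$ points in every ball of radius $1\le\rho\le R$. Assume:*

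*(a) for each terminal, $Y$ contains a link staying more than $R$ from it;*

*(b) no ball of radius at most $R$ that misses the terminals separates two of them.*

*Then, after possibly exchanging $B_1$ and $B_2$, there are paths $P_i$ from $A_i$ to $B_i$, within distance $R$ of $Y$, such that $A_1\cup P_1\cup B_1$ and $A_2\cup P_2\cup B_2$ are more than $K$ apart.*

*Proof.* Put $r=774K$ and $a=\Delta(r)$. Choose an integer $\eta$ with

$$2^\eta>200(4K\eta+a+1)\,|B(1,a+1)|.$$

Put $L=8K\eta$ and $\delta=3KL$. We take $R$ sufficiently large in terms of these numbers.

Let $I$ be the $a$-neighbourhood of $Y$, and let $O_0$ be the set of points at distance $a+1$ from $Y$. Start with $O=O_0$. Whenever two points of $O$ are joined by a path of length at most $2K$ avoiding $I$, but by no path of length at most $L$ in $O$, add the short path to $O$.

Points of $O_0$ have *generation* 0. The generation of a new point is one more than the smaller generation of the two ends of its path. We claim that generation $\eta$ never appears.

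Up to its first appearance, every point of $O$ is within $2K\eta$ of $O_0$, measured in $O$. For $j\le\eta$, a point of generation at least $j$ is, when added, within $2K(\eta+j)$ in $O$ of $2^j$ points of $O_0$. This follows by induction on $j$: the sets for the two ends of its path are disjoint, because those ends were more than $L$ apart in $O$.

For $j=\eta$, this contradicts the growth bound on $Y$ and the choice of $\eta$. So the process stops, and $O$ lies within $a+1+2K\eta$ of $Y$.

Take the graph induced on $I\cup O$ and subdivide each edge with an end in $I$ into $L$ edges. Points at distance at most $2K$ in $G$ are at distance at most $2KL$ in this graph. To see this, follow a geodesic and replace its parts outside $I$ by paths in $O$.

Add a vertex for each terminal, adjacent to all points of $I\cup O$ within $2K$ of that terminal. For large $R$, these four vertices are pairwise more than $258\delta$ apart.

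Every ball $Z$ of radius $129\delta$ in the new graph misses some path from the $A$-vertices to the $B$-vertices. If $Z$ contains a terminal vertex or misses $Y$, this follows from (a). Otherwise let $y\in Z\cap Y$. Since $258\delta=rL$ and $r<a$, the points of $G$ in $Z$ lie in $B(y,r)$. If this ball meets a terminal, use (a) again. If not, use (b) to divert a link around it inside $B(y,\Delta(r))\subseteq I$.

The coarse Menger theorem now gives two paths at distance at least $\delta$. Their parts in $G$ are more than $2K$ apart, and each is more than $2K$ from the terminals of the other. Extend them to their own terminals by geodesics of length at most $2K$. Each added point is within $K$ of its path or of its terminal, and the terminals are far apart. This gives the conclusion. ∎

We may take $R(K)$ to be a nondecreasing integer function.

### 5.4. Forks

A *fork* is a closed path, divided by three *corners* into three *sides*, with a further path, a *leg*, leaving each corner. Given $R$, delete the first and last $100R$ steps of each side, and call the three remaining pieces *terminals*. A leg together with the two deleted pieces at its corner is a *stem*.

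**Lemma 5.4.** *Given $K$, put $R=R(K)$. For all sufficiently large $r$, and any three of the words chosen for $H_r$, there is $W$ with the following property. Let $\Gamma$ consist of the three branches from 1 spelled by the prefixes of length $\ell$ of these words. For all large $\ell$ there is a fork whose legs lead to the three ends of $\Gamma$, such that:*

1. *the sides lie in $B(1,W)$, and each leg lies within $W$ of its branch;*
2. *the stems are pairwise more than $4R$ apart, and each terminal is more than $4R$ from every leg and from the other two sides;*
3. *each stem has at most $100\rho$ points in every ball of radius $1\le\rho\le R$.*

*Proof.* Put $F=1000R$, $t_1=100F$ and $t_2=\Delta(t_1)+100F$. Let $r\ge t_2$. Below, "bounded" means independently of $\ell$. By Lemma 5.2, points of $\Gamma$ at distance $\delta$ are joined along $\Gamma$ by a path of length at most $C(\delta+1)^3$.

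*Straightening $\Gamma$.* The *height* of a point of $G$ is its distance from $\Gamma$. Give a point of height $t$ the weight $\theta^t$, where $\theta=e^{1/(30F)}$. Let $Y$ be a tree of least total vertex weight containing the three ends of $\Gamma$. It consists of a centre $c$ and three *arms*, one of which may a priori be trivial.

The maximal height $t$ of a point $y\in Y$ is bounded. Put $\kappa=\theta/(\theta-1)$, and choose integers $a,b$ with $3\kappa\theta^{-a}\le\frac12$ and $b\theta^{-a}\ge3\kappa+\frac12$. Suppose $t>a$. Walk from $y$ along $Y$ in all directions, stopping at height $t-a$ or after $b$ steps. There are at most three stopping points. Delete the vertices passed before them. Reconnect the stopping points by shortest paths to $\Gamma$ and by paths along $\Gamma$.

If all the walks stop at height $t-a$, we save at least $\theta^t$ and the descents to $\Gamma$ cost at most $\theta^t/2$. Otherwise we save at least $b\theta^{t-a}$ and the descents cost at most $3\kappa\theta^t$. In either case minimality gives $\theta^t/2=O((t+b)^3)$. So $t$ is bounded.

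Now let $x,y\in Y$ be at distance $\delta$ in $G$. We may add a geodesic between them and delete the interior of a part of their path in $Y$, provided this interior avoids $c$. Since the weights are bounded, their distance $d_Y(x,y)$ in $Y$ is bounded by a function of $\delta$. More precisely,

$$d_Y(x,y)\le10\delta\quad\text{if }\delta\le3F.\tag{2}$$

Otherwise we could delete $5\delta-1$ vertices next to one of the two points, say $x$. Each has at least $e^{-1/2}$ times the weight of $x$. The fewer than $\delta$ added vertices each have at most $e^{1/10}$ times that weight. This contradicts minimality.

Each path in $Y$ between two ends stays near $\Gamma$ and changes branch, so it passes boundedly close to 1. Three such points, one on each path, are boundedly close in $Y$. Hence $c$ is boundedly close to 1. Far from $c$, an arm is far from 1 and cannot change branch. So each arm stays boundedly close to its own branch.

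*Adding rungs.* As in proofs of Halin-type grid theorems (compare [AH]), we join the arms in two disjoint annuli. Let $t\in\{t_1,t_2\}$. For large $\ell$, Lemma 5.1 shows that any two arms are joined by a path in $B(c,\Delta(t))\setminus B(c,t)$. By (2), no point of this path is within $F$ of two arms.

Stop the path when it first comes within $F$ of an arm other than its initial arm. Discard the part before it was last within $F$ of the initial arm. Extend both ends to the arms by geodesics of length $F$. Call the result a *rung* and its ends *feet*. A point of the rung at distance $j<F$ from $Y$ lies $j$ steps from a foot.

Make one rung with $t=t_1$. Make another with $t=t_2$, starting from the arm that the first rung missed. Number the arms so that the rungs join $Y_1$ to $Y_2$ and $Y_3$ to $Y_2$. The two rungs are more than $F$ apart, and so are any two feet.

Discard the part of $Y_2$ between $c$ and its first foot. What remains is a fork. Its corners are the feet on $Y_1$ and $Y_3$ and the second foot on $Y_2$. Its legs are the arms beyond these corners.

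Property (1) follows from the straightening. Each stem lies in the union of $Y$ and one geodesic, so property (3) follows from inequality (2). Finally, suppose two points on different sides or legs are within $4R$. By inequality (2) and the shape of the rungs, both lie within $84R$ steps of a common corner. Since the corners are more than $F$ apart, this gives property (2). ∎

## 6. Proof of Theorem A

Virtually free groups have context-free, hence ET0L, word problem. Suppose that $G$ has ET0L word problem and is not virtually free. Section 5 applies to $G$.

### 6.1. Tiles

An ET0L system starts from one symbol. At each step it chooses one of finitely many finite substitutions and applies it to all symbols at once. At each *level* of a derivation, the nonempty yields of the current symbols partition the final word into *tiles*. There is a constant $k\ge2$ such that:

- **(T1)** The first level has one tile, and the last consists of letters. Each tile splits into at most $k$ tiles at the next level.
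- **(T2)** The tiles of one level take at most $k$ values.
- **(T3)** Each tile belongs to a set of at most $k$ tiles of its level whose product, in order, is trivial.

(T1) is clear. (T2) holds because equal symbols at one level have interchangeable subtrees.

(T3) is the idea of Gilman's shrinking lemma [G]. By Higman's lemma, every sentential form with one marked symbol has a subsequence of bounded length that contains the mark and is itself a sentential form. Continue the derivation from that subsequence with the same subtrees.

### 6.2. The loop

We first define a finite rooted tree whose vertices have integer *scales*.

A *gadget of order $j$* is associated with an interval $J$ of $2^j-1$ integers, with midpoint $\mu$. It starts with a top edge and a complete binary tree of depth $2k+2$ below that edge. All these vertices have scale $\mu$.

If $j>1$, let $J_-$ and $J_+$ be the two halves of $J\setminus\{\mu\}$. From each bottom vertex attach two downward paths, along which the scale moves monotonically by unit steps to the midpoints of $J_-$ and $J_+$. At their ends attach gadgets of order $j-1$ for $J_-$ and $J_+$. Finally, attach a leaf of the same scale to every vertex of degree 2.

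Let $\mathcal T$ be the gadget of order $9k+1$ with scales $1,2,\dots$.

Choose numbers $0=K_0<K_1=1<K_2<\cdots$ inductively as follows. Given $K_i$, take $r_i$ as in Lemma 5.4, with $r_i\ge R(K_i)$ and $r_i$ increasing in $i$. Give each vertex of scale $i$ three new words chosen for $H_{r_i}$.

Let $W_i$ be three times a common upper bound for $R(K_i)$, the constants $W$ of Lemma 5.4 obtained so far, and the lengths of the spellings of the generators used so far. Consider the elements that have two expressions

$$c\,u_1^{\pm1}u_2^{\pm1}u_3^{\pm1}u_4^{\pm1}\,c',\qquad c,c'\in B(1,W_i),\tag{3}$$

in which all the nonempty factors $u$, across both expressions, come from different words of scale at most $i$. By Lemma 5.2 applied to the longest factor, there are finitely many such elements. Choose $K_{i+1}$ larger than all their lengths.

Now take $\ell$ very large. Label the half-edges at each vertex by the prefixes of length $\ell$ of distinct words of that vertex, read away from the vertex. The labels draw $\mathcal T$ in $G$. By Lemma 5.2, parts of the drawing separated in $\mathcal T$ by a whole half-edge are as far apart as we wish. Put the translated fork of Lemma 5.4 at each vertex.

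For an edge $e$ whose smaller endpoint scale is $i$, apply Lemma 5.3 with $K=K_i$. The set $Y$ is the union of the two stems that meet at the midpoint of $e$. The terminals are the two adjacent to each of these stems. The growth condition and (a) follow from Lemma 5.4.

For (b), note that the ends of all six legs lie in one coset of $H_{r_i}$. Each terminal is joined to two of these ends by two stems more than $4R(K_i)$ apart. For large $\ell$, one of those two stems misses the given ball and ends more than $D_{r_i}$ from its centre. Now apply Lemma 5.1.

We obtain two paths for $e$, its *strands*. At a vertex of degree 3, each terminal receives one strand from each of two edges; join these strands inside the terminal. At the root and at each leaf, join the two strands by a geodesic. The result is a closed path, which we read from the root as a trivial word $w$.

This path goes down each edge along one strand, goes around the subtree below, and returns along the other strand. Call this factor $I(e)$.

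Give each point visited by the path a *location* in $\mathcal T$. An interior point of a strand is located at a nearest interior subdivision point of its edge, the edge being subdivided into its $2\ell$ generators. Every other point is located at its vertex. A point is within $W_i$ of the image of its location, provided the scales at that vertex or edge are at most $i$.

The *route* of a factor of $w$ is the path in $\mathcal T$ between the locations of its ends. The value of the factor is the label of its route, multiplied on each side by an element bounded independently of $\ell$. If the route meets the interior of an edge, the factor shares a letter with a strand of that edge.

Fix a derivation of $w$. For large $\ell$, Lemma 5.2 gives two facts, the second by (T3).

- **(R1)** If the route of a tile covers more than $\ell/2k$ generators of a half-edge, then every tile of the same value meets a strand of that edge.
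- **(R2)** If the route of a tile contains a whole half-edge, then the route of another tile of its level covers more than $\ell/2k$ generators of that half-edge.

### 6.3. An upper bound

Call a tile *heavy* if it lies in $I(e_0)$, where $e_0$ is the root edge, and contains $I(e)$ for some leaf edge $e$. A heavy tile is *long* if its route contains a whole edge, and *local* otherwise.

The route of a local tile contains at most one vertex. The *centre* of the tile is this vertex if there is one, and otherwise the lower vertex of the edge containing the route. The centre is an ancestor of every leaf whose factor $I(e)$ lies in the tile. The *scale* of a local tile is the scale of its centre.

**Lemma 6.1.** *Each level has at most $4k$ long tiles, and its local tiles have at most $5k$ different scales.*

*Proof.* By (R1), all long tiles of one value meet a strand of a single edge. A heavy tile is not contained in a strand, so at most two heavy tiles of one level meet a given strand. With (T2), this proves the first bound.

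Let a local tile have value $g$ and a centre $v$ of scale $i$. Its ends lie on different passages of the loop through the open star of $v$. A passage consists of two strands joined in a terminal, or of a single strand if $v$ is the root. By Lemmas 5.3 and 5.4(2), different passages are more than $K_{i-1}$ apart. So $|g|>K_{i-1}$.

Suppose another local tile of value $g$ has scale at most $i-2$. The two centres then have no incident edge in common. So $g$ has two expressions as in (3), using scales at most $i+1$, and $|g|<K_{i+2}$.

At most three integers $i$ satisfy $K_{i-1}<|g|<K_{i+2}$. Allowing also for the lowest scale that occurs and the next one, local tiles of value $g$ have at most five scales. Apply (T2). ∎

### 6.4. A lower bound

**Lemma 6.2.** *Let $e$ be the top edge of a gadget in $\mathcal T$. Let $I_1,\dots,I_N$, with $N=2^{2k+2}$, be the factors belonging to the bottom edges of its complete binary tree, in order. Then some tile lies in $I(e)$ and contains some $I_a$.*

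*Proof.* Suppose not. Consider the first level at which no tile contains $I(e)$. By (T1), at most $k-1$ of the $I_a$ are cut at this level. The others lie in the first or the last tile meeting $I(e)$. By symmetry, assume the first contains more than $N/4$ of them. It then contains $I(f_0)$, where $f_0$ is the edge directly above the subtree with the first $N/4$ bottom edges.

Follow the tile containing the first letter of $I(e)$ through later levels. It loses at most $k-1$ of the $I_a$ at each step. So at some level this tile, call it $Q$, contains between 1 and $k$ of them. Every other tile of that level meeting $I(f_0)$ lies in $I(e)$, and so contains no $I_a$.

On the path from $f_0$ to the first bottom edge there are at least $k+1$ edges $f$ with more than $k$ bottom edges below them. For each such $f$, the route of $Q$ contains $f$, and $Q$ contains the descending strand of $f$. By (R2), another tile $Q_f$ has a route covering more than $\ell/2k$ generators of a half-edge of $f$. It must meet the ascending strand of $f$.

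By (T2), there are $f\ne f'$ such that $Q_f$ and $Q_{f'}$ have the same value. By (R1), $Q_{f'}$ then meets the ascending strands of both $f$ and $f'$. Some $I_a$ lies between these two strands, so $Q_{f'}$ contains it. This is a contradiction. ∎

**Lemma 6.3.** *For a gadget of order $j$ in $\mathcal T$ with top edge $e$, some level has $j$ heavy tiles in $I(e)$, of which the local ones have distinct scales.*

*Proof.* For $j=1$ this is Lemma 6.2. For $j>1$, that lemma gives a tile $Q\subseteq I(e)$ containing the factors of two gadgets of order $j-1$, one for $J_-$ and one for $J_+$. By induction, each has a suitable family of $j-1$ tiles at some level after that of $Q$.

Suppose the level for $J_-$ is no later than the level for $J_+$; the other case is symmetric. At the level for $J_-$, let $Q'$ be the tile containing one member of the family for $J_+$. It is heavy, lies in $Q$, and is not in the family for $J_-$.

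If $Q'$ is local, its centre belongs to the given gadget and is an ancestor of a leaf of the gadget for $J_+$. So its scale is at least $\mu$. The local tiles in the family for $J_-$ have scales in $J_-$. Adding $Q'$ to that family completes the induction. ∎

Lemma 6.3 for $\mathcal T$ gives $9k+1$ heavy tiles at one level, the local ones having distinct scales. This contradicts Lemma 6.1. Hence every group with ET0L word problem is virtually free.

Finally, a group with EDT0L word problem is virtually free by what we have proved, and torsion by [BEEGL]. So it is finite. Finite groups have regular, hence EDT0L, word problem. This proves Theorem A. ∎
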